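\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim*}{Claim}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\AVR}{AVR}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathcal{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ce}{\mathfrak{C}_{\varepsilon}}
\newcommand{\Cw}{\mathfrak{C}_{\mathrm{WPIC}}}

\begin{document}

\title[Ricci pinching and isotropic curvature]{On Ricci pinched manifolds with nonnegative isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
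We study manifolds of dimension $n\ge5$ with nonnegative isotropic curvature and pinched Ricci curvature. We prove that a complete manifold of this kind with maximal volume growth is isometric to $\R^n$. This confirms Hamilton's pinching conjecture under these assumptions, without any PIC1 condition. We also obtain a local lower bound for the harmonic radius, and a compactness and finiteness theorem which needs no upper curvature bound.
\end{abstract}

\maketitle

\section{Introduction and main results}

A Riemannian manifold is \emph{Ricci pinched} if $\Ric\ge\varepsilon\Sc g\ge0$ for some $\varepsilon>0$, where $\Sc$ is the scalar curvature. Hamilton conjectured that a complete Ricci pinched $3$-manifold is compact or flat. This was proved through the work of Chen and Zhu \cite{CZ}, Lott \cite{Lott}, Deruelle, Schulze and Simon \cite{DSS1}, and Lee and Topping \cite{LT1}.

In higher dimensions, the conjecture has been studied under stronger pinching conditions which are preserved by Ricci flow, see \cite{NW,LT2}. Deruelle, Schulze and Simon \cite{DSS2} showed that PIC1 pinched manifolds with maximal volume growth are Euclidean, see also Chan, Lee and Peachey \cite{CLP}. Deruelle, Lee, Schulze, Simon and Topping \cite{DLSST} then removed the volume assumption. These proofs construct an immortal Ricci flow which stays pinched, and analyze its blow-down.

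It is natural to ask whether PIC1 can be weakened to nonnegative isotropic curvature, the condition of Micallef and Moore \cite{MM}. This condition is also preserved by Ricci flow \cite{BS,Ng}, and its pinching theory on compact manifolds was recently completed by Brendle and Tsiamis \cite{BT}. However, it permits neckpinches and does not control the sign of the Ricci curvature, so the immortal pinched flow is no longer available. In this paper, we answer the question for manifolds with maximal volume growth.

Let $\Cw$ be the cone of curvature operators with nonnegative isotropic curvature. For $\varepsilon\in(0,\frac1n]$, let
\[
\Ce:=\{\Rm\in\Cw\mid \Ric\ge\varepsilon\Sc g\}.
\]
Our main result is the following gap theorem.

\begin{theorem}[Corollary \ref{cor gap}]\label{thm1}
Let $(M,g)$ be a complete noncompact Riemannian manifold of dimension $n\ge5$ with $\Rm_g\in\Ce$ for some $\varepsilon>0$. If $(M,g)$ has maximal volume growth, then it is isometric to $\R^n$.
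\end{theorem}

No bound on the curvature is assumed, and the isotropic curvature need not be pinched. A PIC1 pinched manifold has curvature in $\Ce$ for some $\varepsilon$, so for $n\ge5$ Theorem \ref{thm1} contains the pinching theorem of \cite{DSS2}. The proof also gives a local estimate, in which the pinching only has to hold up to a constant. We write $\I$ for the curvature operator of sectional curvature $1$.

\begin{theorem}[Theorem \ref{thm local}]\label{thm2}
For any $n\ge5$, $\varepsilon\in(0,\frac1n]$ and $v_0>0$, there exist $\beta(n,\varepsilon)>0$ and $r_0,C>0$ depending on $n,\varepsilon,v_0$ with the following property. Suppose $B(p,1)\subset\subset M^n$ and
\[
\left\{\;\begin{aligned}
&\Rm+\I\in\Ce\text{ on }B(p,1);\\
&\Vol B(p,1)\ge v_0.
\end{aligned}\right.
\]
Then there are harmonic coordinates on $B(p,r_0)$ in which $\frac12\delta\le g\le2\delta$ and $[g]_{C^\beta}\le C$. Moreover,
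\[
\int_{B(p,r)}|\Rm|\le Cr^{n-2+2\beta}\quad\text{for all }r\le r_0.
\]
\end{theorem}

Any bounded set of curvature operators satisfies $\Rm+K\I\in\Ce$ for large $K$ if $\varepsilon<\frac1n$. Hence the first part of the next result extends Cheeger's finiteness theorem. The second part is an analogue, for isotropic curvature under Ricci pinching, of a theorem of Bamler, Cabezas-Rivas and Wilking \cite{BCW}.

\begin{corollary}[Corollary \ref{cor compact}]\label{cor3}
Let $n\ge5$, $\varepsilon\in(0,\frac1n]$ and $v_0,D,K>0$. Consider the closed $n$-manifolds with $\Rm+K\I\in\Ce$, volume at least $v_0$ and diameter at most $D$.
\begin{enumerate}
\item[(i)] They form a precompact family in the $C^{\beta'}$ Cheeger--Gromov topology for every $\beta'<\beta$, and have finitely many diffeomorphism types.
\item[(ii)] If $K\le K_0(n,\varepsilon,v_0,D)$, each of them admits a metric with nonnegative isotropic curvature and nonnegative Ricci curvature.
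\end{enumerate}
\end{corollary}

\begin{remark}
We do not decide whether the volume assumption can be removed, with flatness as the conclusion. Dimension $4$ is also not covered, since Lemma \ref{lma alg} (i) fails there.
\end{remark}

We now describe the proof. For $n\ge5$ and $\Rm\in\Ce$, the Einstein tensor is nonnegative and divergence free, and its eigenvalues are constrained like those of the stress tensor of a stationary varifold of dimension greater than $n-2$. We can therefore adapt two classical arguments for varifolds, the monotonicity formula and the use of convex barriers \cite{Simon}. If the theorems fail, a blow-up argument produces a non-flat space with a H\"older continuous metric which is asymptotic to flat cones. Monotonicity forces its curvature to decay faster than any power of the distance to a certain core. We then run Ricci flow for a very short time. The flow carries curvature out of the core, and almost preserves $\Cw$. A convex barrier shows that these two effects are incompatible.

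Several tools come from earlier work. We use Anderson's harmonic radius argument \cite{And}, the Cheeger--Colding theory \cite{CC1,CC2,Col}, the slicing argument of Cheeger and Naber \cite{CN}, and the heat kernel bound of \cite{BCW}. Completing a domain conformally before running the flow is a device used by Hochard \cite{Hoc}. The Coulomb gauge is due to Uhlenbeck \cite{Uhl}, and was developed in Morrey spaces in \cite{MR,TT}.

The paper is organized as follows. Section 2 collects properties of the Einstein tensor. Section 3 contains the curvature estimates in harmonic coordinates. In Section 4, we construct Ricci flows on regular parts of limit spaces. In Section 5, we carry out the blow-up, and in Section 6 we rule out the resulting space. Section 7 contains the applications. Two appendices treat Coulomb frames and a Liouville lemma. Throughout, $n\ge5$ and manifolds are connected. Unless we say otherwise, $c$ and $C$ denote positive constants depending only on $n$ and $\varepsilon$.

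\section{The curvature cone and the Einstein tensor}

In this section, we record two properties of the Einstein tensor
\[
T:=\tfrac12\Sc g-\Ric,\qquad \tr T=\tfrac{n-2}{2}\Sc .
\]
Recall that $\Rm\in\Cw$ means
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\ge0
\]
for all orthonormal $4$-frames. We fix the exponent
\[
q:=\frac{n-2}{1-2\varepsilon}>n-2 .
\]

\begin{lemma}\label{lma alg}
\textup{(i)} If $\Rm\in\Cw$, then $\Sc\ge0$ and $T\ge0$.

\textup{(ii)} If $\Rm\in\Ce$, then $T\le q^{-1}(\tr T)g$ and $|\Rm|\le C\Sc$.
\end{lemma}

\begin{proof}
In any dimension at least $4$, the average of the isotropic curvatures is a positive multiple of the scalar curvature. For a unit vector $e$, the restriction of $\Rm$ to $e^\perp$ has scalar curvature $2T(e,e)$. Since $n-1\ge4$, (i) follows.

The first inequality in (ii) restates $\Ric\ge\varepsilon\Sc g$. For the second, by compactness it suffices to show that $\Sc=0$ implies $\Rm=0$. In this case $\Ric=0$ and all isotropic curvatures vanish. Replacing $e_4$ by $-e_4$ gives $R_{1234}=0$ in every orthonormal frame, so the Weyl tensor vanishes as well.
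\end{proof}

The next lemma is a form of the Bianchi identity whose error is quadratic in the connection. It is known in general relativity as Sparling's identity.

\begin{lemma}\label{lma sparling}
Let $\{e_a\}$ be a smooth orthonormal frame on an open set $U$, with connection form $A$. Then for every Lipschitz function $\phi$ with compact support in $U$,
\[
\Big|\int T(e_a,\nabla\phi)\,dV\Big|\le C\int|A|^2|\nabla\phi|\,dV .
\]
\end{lemma}

\begin{proof}
Let $\{e^a\}$ be the dual coframe and $\Omega=dA+A\wedge A$. Put $\sigma_a=\sum_{b,c}A^{bc}\wedge *(e^a\wedge e^b\wedge e^c)$. Since $de=-A\wedge e$, we have
\[
d\sigma_a=\sum_{b,c}\Omega^{bc}\wedge*(e^a\wedge e^b\wedge e^c)+O(|A|^2)=\pm2*T(e_a,\cdot)+O(|A|^2).
\]
The lemma follows from $\int d\phi\wedge d\sigma_a=0$.
\end{proof}

\section{Curvature estimates}

In this section, we show that a pinched metric which is $C^0$-close to the Euclidean metric in harmonic coordinates is H\"older continuous. We then apply this to limit spaces. We write $B_r$ for Euclidean balls.

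\begin{lemma}\label{lma morrey}
There exist $\eta_0(n,\varepsilon)>0$ and $\beta(n,\varepsilon)\in(0,\frac12]$ such that the following holds for $\eta\le\eta_0$. Let $g$ be a smooth metric on $B_2$ for which the coordinates are harmonic, with $|g-\delta|\le\eta$ and $\Rm+\eta\I\in\Ce$. Then
\begin{equation}\label{eqn morrey}
\int_{B_r(x)}\big(|\Rm|+|\partial g|^2\big)\le C\eta\,r^{n-2+2\beta}\quad\text{for }x\in B_1,\ r\le\tfrac12 .
\end{equation}
In particular, $[g]_{C^\beta(B_1)}\le C\eta^{1/2}$.
\end{lemma}

\begin{proof}
Let $S\ge0$ and $\hat T$ be the scalar curvature and the Einstein tensor of $\Rm+\eta\I$. Then $|\Rm|\le C(S+\eta)$. The Bochner formula gives
\begin{equation}\label{eqn bochner}
\tfrac12\Delta_g g^{ij}=\langle\nabla^2x^i,\nabla^2x^j\rangle+\Ric(\nabla x^i,\nabla x^j).
\end{equation}
The trace of the right hand side is at least $c(|\partial g|^2+S)-C\eta$. Since $\Delta_g=g^{ij}\partial_i\partial_j$, testing against a cut-off function gives
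\begin{equation}\label{eqn start}
\int_{B_{3/2}}(S+|\partial g|^2)\le C\eta .
\end{equation}
Fix $x\in B_1$ and let
\[
\omega(r)=r^{2-n}\int_{B_r(x)}S,\qquad e(r)=r^{2-n}\int_{B_r(x)}(|\partial g|^2+\eta).
\]
We claim that for $\theta\in(0,\frac12)$,
\begin{align}
\omega(\theta r)&\le\theta^{q-n+2}\omega(r)+C_\theta\big(e(r)+\eta\,\omega(r)\big),\label{eqn omega}\\
e(\theta r)&\le C\theta^2e(r)+C_\theta\,\eta\big(e(r)+\omega(r)\big).\label{eqn e}
\end{align}
By scaling and translation, we may take $r=1$ and $x=0$.

For \eqref{eqn omega}, let $Y(z)=(\max\{|z|,\theta\}^{-q}-1)_+\,z$. By Lemma \ref{lma alg} (ii), up to an error $C_\theta\eta S$, the function $\hat T_{ij}\partial_jY^i$ equals $(\theta^{-q}-1)\tr\hat T$ on $B_\theta$ and is at least $-\tr\hat T$ on $B_1\setminus B_\theta$. Apply Lemma \ref{lma sparling} to the components of $Y$ and the Gram--Schmidt frame, for which $|A|\le C|\partial g|$. This gives $\int\hat T_{ij}\partial_jY^i\le C_\theta(e(1)+\eta\omega(1))$, and \eqref{eqn omega} follows.

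For \eqref{eqn e}, let $f=g^{ij}$ and let $f_0$ be the Euclidean harmonic function on $B_1$ with the same boundary values. Then $|f-f_0|\le C\eta$. Testing \eqref{eqn bochner} with $f-f_0$, we get
\[
\int_{B_1}|\partial(f-f_0)|^2=\int_{B_1}\partial f\cdot\partial(f-f_0)\le C\eta\big(e(1)+\omega(1)\big).
\]
Together with $\int_{B_\theta}|\partial f_0|^2\le\theta^n\int_{B_1}|\partial f|^2$, this proves \eqref{eqn e}.

Choose $\theta$ with $\theta^{q-n+2}\le\frac14$ and $C\theta^2\le\frac18$. For small $\eta_0$, the function $F=\omega+8C_\theta e$ satisfies $F(\theta r)\le\frac12F(r)$. Iterating from \eqref{eqn start} gives \eqref{eqn morrey}. The H\"older bound is Morrey's lemma.
\end{proof}

In a better frame, the error in Lemma \ref{lma sparling} is small compared with the curvature itself. Fix a cube $\mathcal Q\subset B_{1/2}$ centered at the origin.

\begin{lemma}\label{lma div}
After decreasing $\eta_0$, a metric as in Lemma \ref{lma morrey} has the following properties.
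\begin{enumerate}
\item[(i)] $\big|\int T_{ij}\partial_j\phi\,dx\big|\le C\eta^{1/2}\sup|\partial\phi|\int_{\mathcal Q}|\Rm|$ for all $\phi\in C^1_c(\mathcal Q)$.
\item[(ii)] There is an orthonormal coframe on $\mathcal Q$ with $\|e^a\|_{C^\beta}\le C$ and $\int_{\mathcal Q}|de^a|^2\le C\int_{\mathcal Q}|\Rm|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eqn morrey}, Lemma \ref{lma coulomb} applies to the Gram--Schmidt frame. It gives a frame of class $C^\beta\cap W^{1,2}$ with $|e_a-\partial_a|\le C\eta^{1/2}$ and $\int_{\mathcal Q}|A|^2\le C\eta^{1/2}\int_{\mathcal Q}|\Rm|$. This proves (ii). The frame is a limit of smooth orthonormal frames in $C^0\cap W^{1,2}$, so Lemma \ref{lma sparling} applies to it and gives (i).
\end{proof}

Let $r_h(x)$ be the supremum of all $r$ for which there is an embedding $\Phi:B_r\to M$ with $\Phi(0)=x$, harmonic coordinate functions and $|\Phi^*g-\delta|\le\eta_0$.

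We call a sequence $(M_i,g_i,p_i)$ \emph{admissible} if $\inf_i\Vol B(p_i,1)>0$ and $\Rm+K_i\I\in\Ce$ on $B(p_i,R_i)\subset\subset M_i$, where $R_i\to\infty$ and $0\le K_i\to0$. Let $X$ be the pointed Gromov--Hausdorff limit of such a sequence. We pass to subsequences freely. Write
\[
\Theta(x,r)=\frac{\mathcal H^n(B(x,r))}{\omega_nr^n},\quad\Theta(x)=\lim_{r\to0}\Theta(x,r),\quad\AVR(X)=\lim_{r\to\infty}\Theta(x,r).
\]
A point is \emph{regular} if $\Theta(x)=1$ and \emph{singular} otherwise. We use the following facts from \cite{CC1,CC2,Col}. Volumes of balls converge, and $\Theta(x,\cdot)\le1$ is nonincreasing. If $\Theta(x,\cdot)$ is constant, then $X$ is a metric cone with vertex $x$, and $X=\R^n$ if the constant is $1$. The splitting theorem holds for $X$, and $X$ is not a half-space.

Suppose that $r_h$ is locally uniformly bounded below on the parts of $M_i$ converging to an open set $U\subset X$. By Lemma \ref{lma morrey} and Schauder estimates in divergence form, $U$ is a $C^{1,\beta}$ manifold with a $C^\beta$ metric, and the convergence is $C^{\beta'}$ for $\beta'<\beta$. In particular, $U$ consists of regular points. By solving Dirichlet problems on $M_i$, we also see that
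\begin{equation}\label{eqn approx}
\begin{gathered}
\text{a solution of $\Delta f=a\in\R$ on $U$ is, on compact subsets,}\\
\text{a $C^1$ limit of solutions of $\Delta_{g_i}f_i=a$.}
\end{gathered}
\end{equation}

\begin{proposition}\label{prop eps}
There exists $\theta_1(n,\varepsilon)<1$ such that the following holds for any admissible sequence and any $x_i\to x\in X$.
\begin{enumerate}
\item[(i)] If $\Theta(x,r)\ge\theta_1$, then $r_h(x_i)\ge cr$ for large $i$, and $x$ is regular.
\item[(ii)] If $B(x,2r)$ is isometric to a Euclidean ball, then there are harmonic charts $\Phi_i:B_r\to M_i$ centered at $x_i$ which converge to the isometry, with $\Phi_i^*g_i\to\delta$ uniformly.
\end{enumerate}
\end{proposition}

\begin{proof}
If $r_h$ is locally uniformly bounded below over $B(x,2r)$, then (ii) follows from \eqref{eqn approx} applied to the linear functions. So it suffices to prove (i).

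If (i) fails, after rescaling we find an admissible sequence with $\Vol B(p_i,1)\to\omega_n$ and $r_h(p_i)\to0$. By point-picking, there are points $y_i$ with $d(p_i,y_i)\to0$ and $r_i:=r_h(y_i)\to0$ such that $r_h\ge r_i/2$ on $B(y_i,L_ir_i)$, where $L_i\to\infty$. By volume comparison, $(M_i,r_i^{-2}g_i,y_i)$ converges to $\R^n$. The case of (ii) already proved gives $r_h(y_i)/r_i\to\infty$, which is absurd.
\end{proof}

Thus the regular set is open. By \eqref{eqn morrey}, the measures $|\Rm_{g_i}|\,dV_{g_i}$ subconverge on it to a Radon measure, which we denote by $\mu$.

\begin{lemma}\label{lma flat}
If $\mu$ vanishes near a regular point, then $X$ is flat near that point. If $X$ is a metric cone or splits off a line, then its regular set is flat.
\end{lemma}

\begin{proof}
If $\mu=0$ near $x$, the coframes in Lemma \ref{lma div} (ii) subconverge to a closed orthonormal coframe $dy^1,\dots,dy^n$. Then $y$ is a local isometry.

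For the second statement, let $f$ be half the squared distance from the vertex and $a=1$, or let $f$ be the coordinate of the line and $a=0$. Then $\Delta f=na$ and $|\nabla f|^2-2af$ is constant. The approximations from \eqref{eqn approx} satisfy
\[
\tfrac12\Delta\big(|\nabla f_i|^2-2af_i\big)=|\nabla^2f_i-ag_i|^2+\Ric(\nabla f_i,\nabla f_i).
\]
Test this against a cut-off function in a harmonic chart. The left hand side tends to zero, and $\Ric\ge(c|\Rm|-CK_i)g_i$. Hence $\mu=0$ where $\nabla f\ne0$. This covers every regular point, unless the vertex is regular, in which case $X=\R^n$.
\end{proof}

\section{Existence of Ricci flow on limit spaces}

In this section, we smooth a uniformly regular part of a limit space. It will be important that the constants in the Gaussian factors do not depend on the scale $r_0$.

\begin{proposition}\label{prop flow}
There exist $c_1,C_1>0$ depending only on $n,\varepsilon$ such that the following holds. Let $X$ be the limit of an admissible sequence and let $D\subset X$ be open. Suppose there is $r_0\in(0,1]$ such that $\Theta(x,r_0)\ge\theta_1$ whenever $d(x,D)\le3$. Put
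\[
d_D(x)=d(x,X\setminus D),\qquad\E(x,t)=\exp\Big(-\frac{d_D(x)^2}{C_1t}\Big).
\]
Then there exist $t_0\in(0,1]$, $C_2>0$, a smooth structure on $D$, and a Ricci flow $g(t)$ and a function $w\ge0$ on $D\times(0,t_0]$ with the following properties.
\begin{enumerate}
\item[(i)] $|\Rm|\le2w\le C_2t^{\beta-1}$. Lengths with respect to $g(t)$ and lengths in $X$ agree up to a factor which is at most $2$ and tends to $1$ as $t\to0$.
\item[(ii)] Where $d_D\ge1$, we have $\Rm+\E\I\in\Cw$ and $\Ric\ge(c_1w-\E)g$.
\item[(iii)] Where $d_D\ge1$, we have
\begin{align*}
w(x,t)&\le C_1t^{-n/2}\int_{\bar D}e^{-d(x,y)^2/(C_1t)}\,d\mu(y)+\E(x,t),\\
w(x,t)&\ge c_1t^{-n/2}\int_{B(x,d_D(x))}e^{-C_1d(x,y)^2/t}\,d\mu(y).
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, $C'$ denotes constants which may also depend on $r_0$. Choose bounded open sets $D_i\subset M_i$ converging to $D$. If their diameters grow slowly enough, then $r_h\ge cr_0$ on the $2$-neighborhood of $D_i$.

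The cut-off functions of \cite{CC1} and Sard's theorem give a smooth function $\phi\le1$ which equals $1$ on $D_i$, is negative outside the $1$-neighborhood of $D_i$, has $0$ as a regular value, and satisfies $|\nabla\phi|+|\Delta\phi|\le C$. The Bochner formula gives $\int_{B(x,s)}|\nabla^2\phi|^2\le Cs^{n-2}$ for $s\le cr_0$.

The metric $\tilde g=\phi^{-2}g_i\ge g_i$ on $\{\phi>0\}$ is complete and has bounded curvature, with
\[
|\Rm_{\tilde g}|_{\tilde g}\le C\big(\phi^2|\Rm_{g_i}|+\phi|\nabla^2\phi|+|\nabla\phi|^2\big).
\]
For $s\le cr_0$, the ball $B_{\tilde g}(x,s)$ is comparable to $B_{g_i}(x,\phi(x)s)$. Using \eqref{eqn morrey} and $\beta\le\frac12$, we obtain
\begin{equation}\label{eqn tilde}
cs^n\le\Vol B_{\tilde g}(x,s)\le Cs^n,\qquad\int_{B_{\tilde g}(x,s)}|\Rm_{\tilde g}|\le C's^{n-2+2\beta}.
\end{equation}

Let $\tilde g(t)$ be Shi's solution \cite{Shi} starting from $\tilde g$. Write $k(t)=\sup|\Rm_{\tilde g(t)}|$ and $\Box=\partial_t-\Delta$. Fix a small $\delta(n,\varepsilon)>0$. Consider the maximal subinterval of $[0,t_0]$ on which the flow exists with $tk(t)\le1$ and $\int_0^tk\le\delta$, where $t_0(n,\varepsilon,r_0)$ is small. On this interval the metrics are uniformly equivalent.

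By \cite[Proposition 3.1]{BCW}, a complete Ricci flow with $|\Rm|\le A/t$ and $\Vol B_{g(t)}(x,\sqrt t)\ge t^{n/2}/A$ has a Gaussian upper bound for the kernel of $\Box-\Sc$, with constants depending only on $n$ and $A$. Since $\int k\le\delta$, the kernel $H(x,t;y)$ of $\Box$ from time $0$ satisfies the upper bound in
\begin{equation}\label{eqn gauss}
ct^{-n/2}e^{-Cd_{\tilde g}(x,y)^2/t}\le H(x,t;y)\le Ct^{-n/2}e^{-d_{\tilde g}(x,y)^2/(Ct)} .
\end{equation}
For the lower bound, note that $\int H(\cdot,t/2;y)\ge\frac12$. By \eqref{eqn tilde}, volumes grow at most like $e^{C's}$. The upper bound then shows that $H(x',t/2;y)\ge ct^{-n/2}$ for some $x'$ within distance $C\sqrt t$ of $y$. On $[t/4,t]$ the flow has bounded geometry at scale $\sqrt t$, so a chain of parabolic Harnack inequalities gives the lower bound.

Let $w$ and $w'$ be the bounded solutions of the heat equation with
\[
w(0)=|\Rm_{\tilde g}|,\qquad w'(0)=K_i+\mathbf 1_{D_i^c}|\Rm_{\tilde g}| .
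\]
Since $\Box|\Rm|\le Ck|\Rm|$, we have $|\Rm|\le2w$. By \eqref{eqn tilde} and \eqref{eqn gauss}, $w\le C't^{\beta-1}$. Hence the maximal interval is all of $[0,t_0]$ if $t_0$ is small.

Let $l=\inf\{a\ge0\mid\Rm+a\I\in\Cw\}$. The convex cone $\Cw$ is preserved by Hamilton's ODE \cite{BS,Ng}, and $l\le C|\Rm|$. Therefore $\Box l\le Ckl$ in the barrier sense, which gives $l\le Cw'$. The least Ricci eigenvalue $\lambda$ satisfies $\Box\lambda\ge-Ckw$. By Lemma \ref{lma alg}, $\lambda\ge2c_1w-Cw'$ at $t=0$. The maximum principle yields
\[
\lambda\ge\Big(2c_1-C\int_0^tk\Big)w-Cw'\ge c_1w-Cw' .
\]
At a point with distance $d\ge\frac12$ from $D_i^c$, we have $w'\le K_i+C't^{\beta-1}e^{-d^2/(Ct)}$. After decreasing $t_0$, the factor $C't^{\beta-1}$ is absorbed by half of the exponent.

Finally, let $i\to\infty$. By Shi's estimates and the local form of Hamilton's compactness theorem, the flows and the functions $w$ subconverge smoothly on $D_i$ for $t>0$. Since $\tilde g(t)$ and $g_i$ agree on $D_i$ up to a factor $1+C't^\beta$, the limit flow lives on $D$. Properties (i)--(iii) follow from the above estimates.
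\end{proof}

\section{Blow-up analysis}\label{sect blowup}

Fix $v>0$. Let $\mathcal X$ be the set of limits $X$ of admissible sequences with $\AVR(X)\ge v$. It is closed under rescaling, change of base point and pointed limits. We will prove that $\R^n$ is its only possible element. \emph{In this section and the next, we assume that $\mathcal X$ contains another space.}

Let $\theta_*$ be the supremum of $\AVR(X)$ over $X\in\mathcal X\setminus\{\R^n\}$. Tangent cones at points and at infinity belong to $\mathcal X$. Hence every singular point has density at most $\theta_*$. By Proposition \ref{prop eps} (i), $\theta_*\le\theta_1$. Taking a limit of tangent cones at infinity, we see that $\theta_*$ is attained by a cone, and so $\theta_*<\theta_1$. We call such a cone \emph{extremal}. We will use the following consequence of volume rigidity several times:
\begin{equation}\label{eqn rigid}
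\begin{gathered}
\text{if $X\in\mathcal X$ has $\AVR(X)\ge\theta_*$ and $x\in X$ is singular,}\\
\text{then $X$ is an extremal cone with vertex $x$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lma cone}
Every extremal cone is isometric to $\R^{n-m}\times(\R^m/\Gamma)$, where $m\ge3$ and $\Gamma\subset O(m)$ is a group of order $1/\theta_*$ acting freely on $S^{m-1}$.
\end{lemma}

\begin{proof}
Write the cone as $\R^{n-m}\times C(Z)$, where $C(Z)$ contains no line. Then $m\ge2$ and $Z$ is connected. By \eqref{eqn rigid}, all points off the spine $\R^{n-m}\times\{o\}$ are regular. By Lemma \ref{lma flat}, the cone is flat there. Thus $Z$ is a spherical space form if $m\ge3$.

We exclude $m=2$ as in \cite[Section 5.1]{CN}. Let $(M_i,p_i)$ converge to the cone, with $p_i$ converging to a vertex. Let $u_i:B(p_i,2)\to\R^{n-2}$ be harmonic $\delta_i$-splitting maps converging to the projection, with $\delta_i\to0$. The slicing theorem \cite[Theorem 1.23]{CN}, which only needs a lower Ricci bound, gives $s_i\to0$ in $\R^{n-2}$ and $\epsilon_i\to0$ with the following property. For each $x\in\Sigma_i:=u_i^{-1}(s_i)\cap B(p_i,1)$ and $r\le1$, there is $A\in GL(n-2)$ such that $Au_i$ is an $\epsilon_i$-splitting map on $B(x,r)$.

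Near regular points, $u_i$ converges in $C^1$ to a submersion. So every regular point of $\{0\}\times C(Z)$ in the unit ball is a limit of points of $\Sigma_i$. Since the vertex is singular, $r_i:=\inf_{\Sigma_i}r_h\to0$. Choose $x_i\in\Sigma_i$ with $r_h(x_i)\le2r_i$. Then $x_i$ converges to the vertex.

The sequence $(M_i,r_i^{-2}g_i,x_i)$ converges to a space $\R^{n-2}\times Y$ with positive $\AVR$, and suitable maps $A_i(u_i-s_i)$ converge to the projection. As before, every regular point of $\{0\}\times Y$ is a limit of points of $\Sigma_i$, where now $r_h\ge1$. Hence the regular points form a nonempty, open and closed subset of $\{0\}\times Y$. So the limit is regular everywhere, and it is flat by Lemma \ref{lma flat}. Having maximal volume growth, it is $\R^n$. Proposition \ref{prop eps} (ii) now contradicts $r_h(x_i)\le2r_i$.
\end{proof}

Next we find a space which resolves such cones at scales bounded from above. We do not obtain a uniform lower bound for these scales. This is why we need the local flows of Section 4.

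\begin{proposition}\label{prop model}
There exist $X\in\mathcal X\setminus\{\R^n\}$ without singular points, a nonempty closed set $\mathcal S\subset X$ and $\Lambda\ge1$ such that $\rho:=d(\cdot,\mathcal S)$ has the following properties.
\begin{enumerate}
\item[(i)] $\Theta\big(y,\rho(y)/(2\Lambda)\big)\ge\theta_1$ for all $y\notin\mathcal S$.
\item[(ii)] For any $x_j\in\mathcal S$ and $r_j\to\infty$, a subsequence of $(X,r_j^{-1}d,x_j)$ converges to an extremal cone based at a vertex, and $r_j^{-1}\rho$ converges to the distance from its spine.
\end{enumerate}
\end{proposition}

\begin{proof}
Take an admissible sequence converging to an extremal cone. The harmonic radius tends to zero at the vertex. Pick points and rescale as in the proof of Proposition \ref{prop eps}. The limit $X_1$ has no singular points and is not $\R^n$. By volume comparison, $\AVR(X_1)\ge\theta_*$, so equality holds.

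For $x\in X_1$, let $s(x)=\sup\{r\mid\Theta(x,r)\ge\theta_1\}$. This function is finite and locally bounded away from zero, and $\Theta(x,s(x))=\theta_1$. By Lemma \ref{lma cone}, we can fix $\Lambda\ge1$ such that, in every extremal cone, unit balls centered at distance at least $\Lambda$ from the spine are Euclidean. Let
\[
\mathcal P=\{x\in X_1\mid s\ge s(x)/2\text{ on }B(x,\Lambda s(x))\}.
\]
Starting from any point and repeatedly halving $s$, we reach $\mathcal P$ in finitely many steps. Hence
\begin{equation}\label{eqn P}
d(y,\mathcal P)\le2\Lambda s(y)\quad\text{for all }y\in X_1.
\end{equation}

\begin{claim*}
If $x_j\in\mathcal P$, then no limit $(X,x)$ of $(X_1,s(x_j)^{-1}d,x_j)$ is $\R^n$ or has a singular point.
\end{claim*}

Indeed, $\Theta(x,1)=\theta_1<1$ and $B(x,\Lambda)$ consists of regular points. By the choice of $\Lambda$, the space $X$ is not an extremal cone. The claim follows from \eqref{eqn rigid}.

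For every $J$, there exists $x_J\in\mathcal P$ with $s\le2s(x_J)$ on $\mathcal P\cap B(x_J,Js(x_J))$. Otherwise there is a sequence $z_l\in\mathcal P$ with $s(z_{l+1})>2s(z_l)$ and $d(z_l,z_{l+1})\le Js(z_l)$. Then $s(z_l)\to\infty$ and $d(z_0,z_l)\le Js(z_l)$. After rescaling by $s(z_l)$, the point $z_0$ subconverges to a singular point, which contradicts the claim.

Let $X$ be a limit of $(X_1,s(x_J)^{-1}d,x_J)$ as $J\to\infty$, and let $\mathcal S$ be the limit of $\mathcal P$. Then \eqref{eqn P} gives (i), and the choice of $x_J$ gives $\Theta(\cdot,2)\le\theta_1$ on $\mathcal S$. In a blow-down as in (ii), all limits of points of $\mathcal S$ are therefore singular. All other points are regular by (i). Now (ii) follows from \eqref{eqn rigid}.
\end{proof}

\section{Decay and vanishing of the curvature}

In this section, we show that the space in Proposition \ref{prop model} cannot exist. Fix an admissible sequence converging to $X$, and its measure $\mu$. Since $X\ne\R^n$, Lemma \ref{lma flat} gives $\mu\ne0$.

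\begin{lemma}\label{lma decay}
For every $N$, we have $\mu\big(B(y,\rho(y)/2)\big)=O(\rho(y)^{-N})$ as $\rho(y)\to\infty$.
\end{lemma}

\begin{proof}
Let
\[
a(s)=\sup\big\{\rho(y)^{2-n}\mu\big(B(y,\rho(y)/2)\big)\mid\rho(y)\ge s\big\}.
\]
This function is nonincreasing. It is bounded, by Proposition \ref{prop model} (i), Proposition \ref{prop eps} (i) and \eqref{eqn morrey}.

Suppose that $s^Na(s)$ is unbounded for some $N$. Then there are $s_j\to\infty$ with $a_j:=a(s_j)>0$ and $s^Na(s)\le2s_j^Na_j$ for $1\le s\le s_j$. Choose $y_j$ with $r_j:=\rho(y_j)\ge s_j$ which realizes $a_j$ up to a factor $2$. Rescale $X$ by $r_j^{-1}$ around a point of $\mathcal S$ nearest to $y_j$. By Proposition \ref{prop model} (ii), the limit is a cone $\R^{n-m}\times(\R^m/\Gamma)$. Off the spine, $a_j^{-1}r_j^{2-n}\mu$ subconverges to a nonzero measure $\bar\mu$ with
\[
\bar\mu\big(B(y,\rho(y)/4)\big)\le2\rho(y)^{n-2}\max\{1,\rho(y)^{-N}\}.
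\]

Choose $i(j)$ so large that the metrics $r_j^{-2}g_{i(j)}$ form an admissible sequence with the same limit, their measures $a_j^{-1}|\Rm|\,dV$ converge to $\bar\mu$, and $K_{i(j)}r_j^2/a_j\to0$. Their normalized Einstein tensors $a_j^{-1}T\,dV$ then subconverge off the spine to a tensor valued measure $\bar T$. By Lemma \ref{lma alg},
\[
0\le\bar T\le q^{-1}(\tr\bar T)g,\qquad c\bar\mu\le\tr\bar T\le C\bar\mu .
\]
In the charts of Proposition \ref{prop eps} (ii), Lemma \ref{lma div} (i) applies with $\eta\to0$. Hence $\bar T$ is divergence free. We lift $\bar T$ to $\R^{n-m}\times(\R^m\setminus\{0\})$. Since $m\ge3$, Lemma \ref{lma liouville} gives $\bar T=0$, a contradiction.
\end{proof}

Fix $x_0\in\mathcal S$ and write $r=d(x_0,\cdot)\ge\rho$. We work in the conical regions
\[
V(\sigma,R)=\{\rho^2>\sigma r^2,\ r>R\}.
\]
By an \emph{admissible projection} we mean an orthogonal projection of rank at least $3$ in a tangent space.

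\begin{lemma}\label{lma functions}
Let $0<\sigma<\sigma'<1$, and let $h$ be a smooth metric on $V(\sigma,R)$. Suppose that, as $r\to\infty$, the ratio of $h$-lengths to lengths in $X$ tends to $1$, and $r^{2+j}|\nabla^j\Rm_h|\to0$ for every $j$. Then for large $R'$ there are smooth functions $P,Q$ on $V(\sigma',R')$ such that, as $r\to\infty$,
\begin{gather*}
P=\rho^2+o(r^2),\quad Q=r^2+o(r^2),\quad|\nabla P|+|\nabla Q|\le Cr,\\
\nabla^2P=2\pi+o(1),\quad\nabla^2Q=2h+o(1),
\end{gather*}
where $\pi$ is an admissible projection at each point.
\end{lemma}

\begin{proof}
Fix a small $\tau>0$ and consider the balls $B(y,\tau r(y))$ with $y\in V(\sigma',R')$, rescaled by $r(y)^{-1}$. As $r(y)\to\infty$, they subconverge smoothly to Euclidean balls. By Proposition \ref{prop model} (ii) and Lemma \ref{lma cone}, the functions $\rho^2$ and $r^2$ converge uniformly to $|z'|^2$ and $|z|^2$, where $z'$ is the $\R^m$-component of $z\in\R^n$ and $m\ge3$.

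Pulling back these polynomials, we get functions on each ball with the required properties and with scale invariant bounds on all derivatives. On overlaps, their differences are $o(r^2)$. By interpolation, the differences also tend to zero in the scale invariant $C^2$ norm. We patch the functions with a partition of unity subordinate to a cover by such balls with bounded overlap.
\end{proof}

The next lemma is the barrier argument. It is the place where the invariance of $\Cw$ under Ricci flow is used.

\begin{lemma}\label{lma flux}
There exists $\kappa(n,\varepsilon)\in(0,\frac1{100})$ with the following property. Let $g(t)$ be given by Proposition \ref{prop flow} on a set $D\supset\{\rho>4\}$, and fix $t$. Let $u$ be smooth on an open subset of $V(\kappa,5\kappa^{-1/2})$, with $\{u\ge0\}$ closed in $X$. Suppose that on $\{u\ge0\}$ we have $u\le Cr^2$, $|\nabla u|\le Cr$ and
\begin{equation}\label{eqn hess}
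\|\nabla^2u-2\pi\|_{\mathrm{op}}\le20\kappa
\end{equation}
with respect to $g(t)$, for some admissible projection $\pi$ at each point. Then
\[
\int u_+^2\,w\,dV_{g(t)}\le C\int_{\{u>0\}}r^4\E\,dV_{g(t)} .
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop flow} (ii) and Lemma \ref{lma alg} (i), $T\ge-C\E g$. If $\pi$ has rank $m\ge3$, then
\[
\langle T,\pi\rangle=\tfrac{m-2}{2}\Sc+\langle\Ric,g-\pi\rangle\ge cw-C\E .
\]
Since $|T|\le Cw$, a small choice of $\kappa$ gives $\langle T,\nabla^2u\rangle\ge cw-C\E$. By the Bianchi identity,
\[
\operatorname{div}\big(u_+^2\,T\nabla u\big)=2u_+T(\nabla u,\nabla u)+u_+^2\langle T,\nabla^2u\rangle\ge cu_+^2w-Cr^4\E .
\]
By Lemma \ref{lma decay} and Proposition \ref{prop flow} (iii), $w(\cdot,t)$ decays faster than any power of $r$ on $\{u\ge0\}$. So we can integrate without a boundary term at infinity.
\end{proof}

We first use this to improve decay to vanishing.

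\begin{lemma}\label{lma vanish}
For large $R'$, the measure $\mu$ vanishes on $V(5\kappa,R')$. In particular, $X$ is flat there.
\end{lemma}

\begin{proof}
By Proposition \ref{prop model} (i), we can apply Proposition \ref{prop flow} to $D=\{\rho>4\}$. In this proof, constants may depend on $X$ and on this flow, but not on $i$, $j$ or $R$. Note that $\mu(\bar D\cap B(x,s))\le C(1+s)^n$.

On $\{\rho^2>\kappa r^2\}$, the function $w$ decays faster than any power of $r$, locally uniformly in $t>0$. Together with Proposition \ref{prop flow} (i), this shows that $\int_0^{t_0}|\Rm|\,dt\to0$ as $r\to\infty$. By Shi's estimates, Lemma \ref{lma functions} applies with $h=g(t_0)$, $\sigma=\kappa$ and $\sigma'=2\kappa$. For large $R$ and $s\ge0$, put
\[
u_s=P-(4-2^{-s})\kappa Q-R^2,\qquad W_s=\{u_s>0\}.
\]
The sets $\{u_s\ge0\}$ are closed in $X$, decrease with $s$, and lie in $V(2\kappa,R/2)$. With respect to $g(t_0)$, each $u_s$ satisfies \eqref{eqn hess} with $10\kappa$ in place of $20\kappa$. Moreover,
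\begin{equation}\label{eqn nested}
u_s(x)\ge c2^{-s}r(x)^2\quad\text{and}\quad B\big(x,c2^{-s}r(x)\big)\subset W_s\qquad\text{for }x\in W_{s+1/4}.
\end{equation}
Let $t_j=16^{-j}t_0$ and $b_j=\int_{W_j}r^4\,d\mu$. We prove by induction that, if $R$ is large,
\begin{equation}\label{eqn bj}
b_j\le R^{-1}t_j^n\quad\text{for all }j\ge0 .
\end{equation}
The case $j=0$ follows from Lemma \ref{lma decay}.

Assume \eqref{eqn bj} for all indices $i\le j$. Let $x\in W_{i+1/4}$ and $t\in[t_{i+1}/2,t_i]$. Split the integral in the upper bound of Proposition \ref{prop flow} (iii) along the ball in \eqref{eqn nested}. Since $r\ge R/2$, we get
\[
w(x,t)\le Ct_i^{-n/2}\big(r^{-4}b_i+e^{-c4^ir^2}\big)\le CR^{-1}t_i^{n/2}r^{-4}.
\]
Shi's local estimates at scale $\sqrt{t_i}$, for $i=0,\dots,j$, now give
\[
|\Rm|+|\nabla\Rm|\le CR^{-1}r^{-4}\quad\text{on }\overline{W}_{j+1/2}\times[t_{j+1},t_0].
\]
So the metric and its connection change there by at most $CR^{-1}r^{-4}$. For large $R$, it follows that $u_{j+1/2}$ satisfies \eqref{eqn hess} at time $t_{j+1}$. By Lemma \ref{lma flux} and \eqref{eqn nested},
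\[
4^{-j}\int_{W_{j+3/4}}r^4\,w(\cdot,t_{j+1})\,dV\le Ce^{-cR^2/t_{j+1}} .
\]
On the other hand, $w(x,t)\ge ct^{-n/2}\mu(B(x,\sqrt t))$, and $B(y,\sqrt{t_{j+1}})\subset W_{j+3/4}$ for $y\in W_{j+1}$. By Fubini's theorem,
\[
b_{j+1}\le C4^je^{-c16^jR^2}\le R^{-1}t_{j+1}^n
\]
for $R$ large, independently of $j$. This proves \eqref{eqn bj}.

Hence $\mu$ vanishes on $\bigcap_jW_j$, which contains $V(5\kappa,R')$ for large $R'$. Flatness follows from Lemma \ref{lma flat}.
\end{proof}

Now we apply the barrier argument a second time, to a flow which also contains a non-flat part of $X$.

\begin{theorem}\label{thm main}
If $X$ is the limit of an admissible sequence and $\AVR(X)>0$, then $X$ is isometric to $\R^n$.
\end{theorem}

\begin{proof}
Otherwise the assumption of Section \ref{sect blowup} holds for some $v$. Let $X$ now denote the space of Proposition \ref{prop model}. Apply Lemma \ref{lma functions} to the flat metric on $V(5\kappa,R')$, with $\sigma'=6\kappa$. For a large fixed $R$, let
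\[
u=P-7\kappa Q-R^2 .
\]
Then $\{u\ge0\}$ is closed, and $u$ satisfies \eqref{eqn hess} for the flat metric with $15\kappa$ in place of $20\kappa$. Also $\mu(B(x,cr(x)))=0$ whenever $u(x)\ge0$. By Proposition \ref{prop model} (ii), the set $\{u>1\}$ contains a ball $B'$. Fix $L$ such that $B'\subset B(x_0,L)$ and $\mu(B(x_0,L))>0$.

For $J>4L+1$, let $D_J=B(x_0,J)\cup\{\rho>4\}$. Since $X$ has no singular points, Proposition \ref{prop flow} applies to $D_J$, with $r_0$ depending on $J$. On $\{u\ge0\}$ we have
\[
d_{D_J}\ge\max\{\rho-4,\,J-r\}\ge c(r+J).
\]
By Proposition \ref{prop flow} (iii) and Shi's estimates, each derivative of $\Rm$ is $O(e^{-cr^2/t})$ near $\{u\ge0\}$. Hence $g(t)$ converges smoothly there to the flat metric, and $u$ satisfies \eqref{eqn hess} for all small $t$. Lemma \ref{lma flux} gives
\[
\int_{B'}w(\cdot,t)\,dV\le Ce^{-cJ^2/t}\quad\text{for small }t,
\]
where $c$ does not depend on $J$. But the lower bound in Proposition \ref{prop flow} (iii) gives
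\[
w(\cdot,t)\ge c_1\,\mu(B(x_0,L))\,e^{-4C_1L^2/t}\quad\text{on }B' .
\]
Choose $J$ with $cJ^2>4C_1L^2$ and let $t\to0$. This is a contradiction.
\end{proof}

\section{Applications}

In this section, we deduce the results stated in the introduction.

\begin{corollary}\label{cor gap}
Theorem \ref{thm1} holds.
\end{corollary}

\begin{proof}
The constant sequence $(M,g,p)$ is admissible, so Theorem \ref{thm main} applies.
\end{proof}

\begin{theorem}\label{thm local}
Under the assumptions of Theorem \ref{thm2}, we have $r_h(p)\ge c(n,\varepsilon,v_0)>0$. Consequently, Theorem \ref{thm2} holds.
\end{theorem}

\begin{proof}
Suppose that $(M_i,g_i,p_i)$ satisfy the assumptions and $r_i:=r_h(p_i)\to0$. Then $(M_i,r_i^{-2}g_i,p_i)$ is admissible, and its limit has positive $\AVR$ by volume comparison. The limit is $\R^n$ by Theorem \ref{thm main}. Proposition \ref{prop eps} (ii) gives $r_h(p_i)/r_i\to\infty$, which is absurd. The remaining assertions of Theorem \ref{thm2} follow from Lemma \ref{lma morrey} by scaling.
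\end{proof}

\begin{corollary}\label{cor compact}
Corollary \ref{cor3} holds.
\end{corollary}

\begin{proof}
By volume comparison and scaling, Theorem \ref{thm2} applies at every point with uniform constants. The Cheeger--Gromov compactness theorem gives (i).

If (ii) fails, there are counterexamples $M_i$ with $K_i\to0$. They form an admissible sequence, and by (i) the limit $X$ is compact and has no singular points. Apply Proposition \ref{prop flow} with $D=X$, so that $\E=0$. For $t>0$, the metric $g(t)$ has $\Rm\in\Cw$ and $\Ric\ge0$. It is a smooth limit of metrics on the closed manifolds $M_i$, so it lives on a manifold diffeomorphic to $M_i$ for large $i$. This contradicts the choice of $M_i$.
\end{proof}

\appendix

\section{Coulomb frames}

We prove the version of Uhlenbeck's gauge lemma used in Section 3. For a form $A$ on $\mathcal Q$, or on a flat torus, let
\[
\|A\|^2=\sup_{x,\,r}\ r^{2-n-2\beta}\int_{B_r(x)}|A|^2 .
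\]

\begin{lemma}\label{lma coulomb}
Let $A$ be a smooth $\mathfrak{so}(n)$-valued connection form on the closed cube $\mathcal Q$, with curvature $\Omega$. If $\|A\|$ is small enough, there is a map $U:\mathcal Q\to\mathfrak{so}(n)$ with $\|dU\|+\|U\|_{C^\beta}\le C\|A\|$ such that $A'=e^{-U}de^U+e^{-U}Ae^U$ satisfies
\[
\int_{\mathcal Q}|A'|^2\le C\|A\|\int_{\mathcal Q}|\Omega| .
\]
\end{lemma}

\begin{proof}
Reflecting $\mathcal Q$ in its faces gives a flat torus and a Lipschitz folding map from the torus onto $\mathcal Q$. Pull $A$ and $\Omega$ back by this map. The identity $dA+A\wedge A=\Omega$ still holds in the sense of distributions.

We work with reflection invariant maps $U$ of mean zero. Morrey's lemma gives $\|U\|_{C^\beta}\le C\|dU\|$. Write $A'=dU+A+N(U)$. Then $N(0)=0$, and for small $U_1,U_2$,
\[
\|N(U_1)-N(U_2)\|\le C\big(\|A\|+\|dU_1\|+\|dU_2\|\big)\|dU_1-dU_2\| .
\]
The $L^2$ projection $\Pi$ onto exact forms is a singular integral operator, so it is bounded in the Morrey norm $\|\cdot\|$, see \cite{Pee}. The contraction principle solves $dU=-\Pi(A+N(U))$ with $\|dU\|\le C\|A\|$.

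Now $A'$ is coclosed. It has no harmonic part, because no nonzero constant $1$-form is invariant under all the reflections. Hence $A'=d^*\xi$, where $\xi$ has mean zero and $\|\nabla\xi\|\le C\|A\|$. By Morrey's lemma, $\xi$ is continuous and $\sup|\xi|\le C\|A\|$. Since $dA'=e^{-U}\Omega e^U-A'\wedge A'\in L^1$, we obtain
\[
\int|A'|^2=\int\langle dA',\xi\rangle\le C\|A\|\int\big(|\Omega|+|A'|^2\big).
\]
The last term can be absorbed into the left hand side.
\end{proof}

\section{A Liouville lemma}

Write $z=(y,z')\in\R^{n-m}\times\R^m$ and $\rho=|z'|$. Recall that $q>n-2$.

\begin{lemma}\label{lma liouville}
Let $m\ge3$, and let $T$ be a divergence free, symmetric matrix valued Radon measure on $\{\rho>0\}$. Put $\nu=\tr T$. Suppose that $0\le T\le q^{-1}\nu\,\delta$ and that, for some $N$ and $C_0$,
\[
\nu\big(B(z,\rho(z)/4)\big)\le C_0\,\rho(z)^{n-2}\max\{1,\rho(z)^{-N}\}.
\]
Then $T=0$.
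\end{lemma}

\begin{proof}
Let $q_1=q-(n-m)>m-2\ge1$. The trace of $T$ over $\R^m$ is at least $q_1\nu/q$. Fix $\gamma\in(1,q_1)$, and let $\phi(y)=\exp\big(-\tau\sqrt{1+|y|^2}\big)$ with $\tau=(q_1-\gamma)/2$.

For a nonnegative $f\in C_c^\infty(0,\infty)$, test the equation with the vector field $f(\rho)\phi(y)z'$. This is allowed because the bound on $\nu$ is uniform in $y$. Using both $T\ge0$ and $T\le q^{-1}\nu\,\delta$, we get
\begin{equation}\label{eqn test}
\int\phi\,\big(q_1f-\rho\max\{-f',0\}-\tau\rho f\big)\,d\nu\le0 .
\end{equation}
Given $0<\sigma<s\le1$, choose $f$ supported in $[\sigma/2,2]$ such that
\[
\rho f'\ge-\gamma f\text{ on }(0,1],\quad f\ge cs^{-\gamma}\text{ on }[\sigma,s],\quad|f|+|f'|\le C\text{ on }[1,2].
\]
On $\{\rho\le1\}$, the integrand in \eqref{eqn test} is at least $\tau\phi f$. Letting $\sigma\to0$ gives
\[
\int_{\{0<\rho\le s\}}\phi\,d\nu\le Cs^\gamma\int_{\{1\le\rho\le2\}}\phi\,d\nu .
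\]
The same argument at scale $L\ge1$ shows that
\begin{equation}\label{eqn tube}
\nu\big(\{|y|\le L,\ 0<\rho\le s\}\big)\le CC_0\,(s/L)^\gamma L^{n-2}\quad\text{for }s\le L .
\end{equation}

Extend $T$ by zero to $\R^n$. Since $\gamma>1$, cutting off a test field on $\{\rho\le s\}$ produces an error $O(s^{\gamma-1})$, which tends to zero. So the extension is divergence free. Testing with radial fields and using $T\le q^{-1}\nu\,\delta$, as in the proof of \eqref{eqn omega}, we find that $L^{-q}\nu(B_L)$ is nondecreasing. By \eqref{eqn tube} and $q>n-2$, it tends to zero as $L\to\infty$. Hence $\nu=0$.
\end{proof}

\end{document}
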